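\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Inelastic interaction of dark solitons for the\\ cubic--quintic Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the collision of two dark solitons for the equation
$$
i\partial_t\psi+\partial_x^2\psi=\Big[\tfrac12(|\psi|^2-1)+\tfrac34\lambda(|\psi|^2-1)^2\Big]\psi .
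$$
The solitons have speeds $0<|c|<1$. A pure $2$-soliton is a solution which converges exponentially in $H^1$, in both time directions, to a superposition of the same two solitons, up to shifts. In the integrable case $\lambda=0$, there is one for every pair of distinct speeds.

First, we prove that for small $\lambda\neq0$ there is no pure $2$-soliton, whatever the speeds. Second, let $\lambda\neq0$ be arbitrary in $[-\frac12,\frac13]$, a range which contains the purely quintic equation. We obtain the same conclusion for almost every pair of speeds, for all speeds up to $3/4$ of the speed of sound, and for all nearly equal speeds.
\end{abstract}

\section{Introduction}

We are interested in the cubic--quintic Gross--Pitaevskii equation on the line,
\begin{equation}\label{CQ}\tag{CQ}
\mathcal S(\psi):=i\partial_t\psi+\partial_x^2\psi-f(|\psi|^2)\psi=0,\qquad
f(\rho)=\tfrac12(\rho-1)+\tfrac34\lambda(\rho-1)^2,
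\end{equation}
with $|\psi|\to1$ as $|x|\to\infty$. The speed of sound is normalized to $1$, and we always assume
$$-\tfrac12\le\lambda\le\tfrac13 .$$
For $\lambda=0$, this is the integrable Gross--Pitaevskii equation. A small quintic term accounts for the transverse width of an elongated Bose--Einstein condensate \cite{MSESL}. The value $\lambda=\frac13$ gives $f(\rho)=\frac14(\rho^2-1)$, the model proposed in \cite{KNSQ} for a strongly interacting Bose gas.

Set $F(\rho)=\int_1^\rho f$. Where $\psi$ does not vanish, write $\psi=\sqrt\rho\, e^{i\varphi}$, $\eta=1-\rho$ and $v=\partial_x\varphi$. Nonvanishing solutions conserve
$$
E=\int |\partial_x\psi|^2+F(\rho)\quad\text{(energy)},\qquad P=-\int\eta v\quad\text{(momentum)}.
$$
For $0<|c|<1$, let $\kappa=\sqrt{1-c^2}$ and $s=\sqrt{(1+\lambda)^2-4\lambda\kappa^2}$. The dark soliton of speed $c$ is the solution $Q_c(x-ct)$ given by $Q_c=\sqrt{1-\eta}\,e^{i\varphi}$, where
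\begin{equation}\label{eq:sol}
\eta(x)=\frac{2\kappa^2}{1+\lambda+s\cosh\kappa x},\qquad \varphi(x)=-\frac c2\int_0^x\frac{\eta}{1-\eta}.
\end{equation}
It satisfies
\begin{equation}\label{eq:ode}
Q_c''-icQ_c'=f(\rho)Q_c,\qquad |Q_c'|^2=F(\rho),\qquad (\eta')^2=\eta^2\big(\kappa^2-(1+\lambda)\eta+\lambda\eta^2\big).
\end{equation}
Near $\pm\infty$, $Q_c$ is a convergent power series in $e^{-\kappa|x|}$, with a nonzero term of degree one.

Let $c_1>c_2$ be two such speeds, with decay rates $\kappa_1,\kappa_2$. A global solution $\psi$ of \eqref{CQ} is a \emph{pure $2$-soliton} with speeds $c_1,c_2$ if there are $x_1^\pm,x_2^\pm\in\RR$ and $C,\delta>0$ such that, with
$$\Psi^\pm(t,x)=Q_{c_1}(x-c_1t-x_1^\pm)\,Q_{c_2}(x-c_2t-x_2^\pm),$$
one has $\psi-\Psi^\pm\in C(\RR,H^1)$ and
\begin{equation}\label{eq:pure}
\|\psi(t)-\Psi^\pm(t)\|_{H^1}\le Ce^{-\delta|t|}\qquad\text{for }\pm t\ge0 .
\end{equation}
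Such a solution describes an elastic collision. Constant phase factors in front of $\Psi^\pm$ would add no generality, since the limit of $\psi$ as $x\to+\infty$ does not depend on time.

\subsection{Review on the collision problem}

For $\lambda=0$, Zakharov and Shabat \cite{ZS} found explicit multi-solitons by inverse scattering. In particular, a pure $2$-soliton exists for all $c_1>c_2$. The stability of chains of solitons which move away from each other was proved by B\'ethuel, Gravejat and Smets \cite{BGS}.

For general nonlinearities, the stability of one dark soliton was studied by Lin \cite{Lin} and Chiron \cite{Ch}, and that of chains by Berthoumieu \cite{Be}. Collisions are expected to emit sound as soon as integrability is broken; see \cite{KL} and \cite{MSESL} for the physical background. We know of no proof of this for any Schr\"odinger equation with a nonzero background.

\medskip

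The rigorous study of inelasticity goes back to Martel and Merle. They treated two solitons of very different sizes for the quartic (gKdV) equation \cite{MMann}, and two nearly equal solitons for the quartic (gKdV) and (BBM) equations \cite{MMinv,MMbbm}. In \cite{MMbbm}, an approximate solution is expanded in powers of the exponentially small interaction. Outside the integrable case, one of the profiles in this expansion has a tail. A pure $2$-soliton would be localized in space and symmetric, and these properties are incompatible with the tail. A related comparison of tails excludes pure multi-solitons of the quartic (gKdV) equation in an explicit range of speeds \cite{MMimrn}. See also Mu\~noz \cite{Mu} for general (gKdV) nonlinearities, and Perelman \cite{Pe} for a large and a small bright soliton of a Schr\"odinger equation.

For other models, collisions have been described with great precision without deciding whether they are elastic. This is the case in the work of Moutinho \cite{Mo} on slow $\phi^6$ kinks, and in that of Pilod and Valet \cite{PV} on the Zakharov--Kuznetsov equation.

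\subsection{Main results}

We show that the quintic term destroys the elasticity of dark soliton collisions. Both head-on and overtaking collisions are covered.

\begin{theorem}[Inelasticity for all speeds]\label{TH:1}
There exists $\lambda_0>0$ such that, for $0<|\lambda|\le\lambda_0$ and all $c_1>c_2$ in $(-1,1)\setminus\{0\}$, equation \eqref{CQ} has no pure $2$-soliton with speeds $c_1,c_2$.
\end{theorem}

\begin{theorem}[Inelasticity far from the integrable case]\label{TH:2}
Let $\lambda\in[-\frac12,\frac13]$, $\lambda\neq0$. To each speed $c$ one can associate a finite set $\mathcal C(c)$ so that \eqref{CQ} has no pure $2$-soliton with speeds $c_1>c_2$ in any of the following cases.
\begin{enumerate}
\item[\rm(i)] Moderate speeds: $|c_1|\le\frac34$ and $|c_2|\le\frac34$.
\item[\rm(ii)] Nearly equal speeds: $c_1-c_2\le\frac12\min(\kappa_1^2,\kappa_2^2)$.
\item[\rm(iii)] Generic speeds: $c_2\notin\mathcal C(c_1)$ and $c_1\notin\mathcal C(c_2)$. This holds for almost every $(c_1,c_2)$.
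\end{enumerate}
\end{theorem}

\noindent\emph{Comments on the results.}

\medskip
1. By Theorem \ref{TH:1} and \cite{ZS}, for $|\lambda|\le\lambda_0$ and any pair of speeds, a pure $2$-soliton exists if and only if $\lambda=0$. The constant $\lambda_0$ is uniform up to the speed of sound. It comes from a compactness argument and is not explicit. For $|\lambda|>\lambda_0$, we do not decide the null set of pairs left over by Theorem \ref{TH:2}.

\medskip
2. The exponential rate is part of definition \eqref{eq:pure}, as it is in \cite{CJ} and \cite{Mo} for kinks. It is the size of the interaction of two solitons with distinct speeds. We do not prove that it follows from convergence without a rate. We do not treat the black soliton $c=0$, and we give no lower bound on the emitted energy.

\subsection{Strategy of the proofs}

The guiding idea is that of \cite{MMbbm}: expand the solution in powers of the interaction, find a tail in one of the profiles, and show that a pure solution cannot carry it. Here there is no small parameter and the profiles are not explicit. Moreover, each soliton emits tails on both sides, and some of them decay faster than the solitons themselves.

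\medskip
(1) In Section 2, we prove that for $\lambda\ne0$ the first profile always has a tail, that is, a term which is not a power of $e^{-\kappa|x|}$. Otherwise, the profile would extend to the complex plane, with one cut joining the two poles of the soliton. An energy identity along the cut shows that the jump vanishes, and a logarithmic term at the poles then forces the profile to vanish. This logarithm is the one detected by the Painlev\'e test \cite{WTC}. The use of monodromy as an obstruction is in the spirit of Ziglin \cite{Zi}.

\medskip
(2) In Sections 3 and 4, we prove that a pure $2$-soliton has an expansion to all orders along each of its four ends, and that the tails coming from the past coincide with those coming from the future. We use the monotonicity of the momentum \cite{BGS}, contour shifts for Laplace transforms as in \cite{AN}, and a division argument of the kind used in Rellich type theorems \cite{Ho}.

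\medskip
(3) In Section 5, we consider the tail of lowest order. It is emitted by one soliton and has to be stopped completely by the other one. This forces a transmission coefficient to vanish at a particular frequency, which we exclude under the assumptions of the theorems.

\medskip
\noindent\emph{Notation.} We fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a weight $W>0$, we write $u=\OO(W)$ if $u$ is smooth and
$$|\partial^\alpha u|\le C_{\alpha,\epsilon}\,e^{\epsilon(|t|+|x|)}\,W\qquad\text{for all $\alpha$ and all }\epsilon>0 .$$
Let $\YY$ be the space of smooth functions $g(z)$ which have, at each of $\pm\infty$, an expansion in terms $z^le^{-a|z|}$, with $a\in\mathbb C$ and $l\in\mathbb N=\{0,1,\dots\}$. This means that for every $N$, finitely many terms have $\re a<N$, and $g$ differs from their sum by $\OO(e^{-N|z|})$. We denote by $\ord_\pm g\in(-\infty,+\infty]$ the least value of $\re a$ at $\pm\infty$.

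\section{Existence of a tail at the first order}

In this section and in Section 3.1, the speed $c$ is fixed, $Q=Q_c$ and $\rho=1-\eta=|Q|^2$. A perturbation $e^{\sigma t}Y(x-ct)$ of the pair $(\psi,\bar\psi)$ solves the linearized equation if $\LL(\sigma)Y=0$, where
$$
\LL(\sigma)\begin{pmatrix}Y_+\\Y_-\end{pmatrix}=
\begin{pmatrix}Y_+''-icY_+'+(i\sigma-f-\rho f')Y_+-f'Q^2Y_-\\[2pt]
Y_-''+icY_-'-(i\sigma+f+\rho f')Y_--f'\bar Q^2Y_+\end{pmatrix}
$$
and $f,f'$ are evaluated at $\rho$.

\begin{proposition}[Existence of a tail]\label{PR:tail}
Let $\lambda\neq0$, and let $\sigma,b$ be nonzero real numbers. Assume that $\LL(\sigma)Y=0$, and that $e^{-bx}Y\in\YY^2$ has only terms $e^{-n\kappa|x|}$, $n\in\mathbb N$, in its expansions at $\pm\infty$. Then $Y=0$.
\end{proposition}

The proof occupies Sections 2.1--2.3.

\subsection{Reduction to a scalar equation}

In the frame moving at speed $c$, the density $\rho$ of a nonvanishing solution and its current $J=2\im(\bar\psi\partial_x\psi)-c\rho$ satisfy
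$$
\partial_t\rho+\partial_xJ=0,\qquad \partial_tJ+\partial_x\Big(\frac{J^2+(\partial_x\rho)^2}{\rho}+\varpi(\rho)-\partial_x^2\rho\Big)=0,
$$
where $\varpi=2(\rho f-F)=\frac{1-3\lambda}2(\rho^2-1)+\lambda(\rho^3-1)$. For the soliton, $J=-c$ and
\begin{equation}\label{eq:flux}
\frac{c^2+(\rho')^2}{\rho}+\varpi(\rho)-\rho''=c^2 .
\end{equation}
Let $\sigma\in\mathbb C\setminus\{0\}$ and $\LL(\sigma)Y=0$. Let $\dot\rho$, $\dot J$ be the corresponding variations of $\rho$, $J$, and set $m=-\dot J/\sigma$. The first equation gives $\dot\rho=m'$. The second one gives
\begin{equation}\label{eq:M}
\MM m:=m''''-\Big(\frac{2\rho'}\rho m''+Bm'+\frac{2c\sigma}\rho m\Big)'+\sigma^2m=0,\qquad
B=\varpi'(\rho)-\frac{c^2+(\rho')^2}{\rho^2}.
\end{equation}
If $m=0$, then $Y$ is a constant multiple of $(Q,-\bar Q)$, and so $Y=0$ since $\sigma\neq0$. Hence $Y\mapsto m$ is a bijection between the two four-dimensional spaces of solutions. Substituting $m=\rho u$ and using \eqref{eq:flux}, we find
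\begin{equation}\label{eq:U}
\MM(\rho u)=(\rho u'')''-(Au')'-2c\sigma u'+\sigma^2\rho u,
\end{equation}
where
\begin{equation}\label{eq:A}
A=\rho\varpi'-\frac{c^2}\rho+\frac{3(\rho')^2}\rho-3\rho''=\frac{3\lambda-1}2\rho^2+\frac32(1-\lambda)+3c^2-\frac{4c^2}\rho .
\end{equation}

\subsection{Behavior at the complex poles}

Let $\lambda\ne0$. By \eqref{eq:sol}, $\rho$ is a rational function of $\zeta=e^{\kappa x}$. It has two simple poles $\zeta_\pm$, the roots of $s\zeta^2+2(1+\lambda)\zeta+s$.

The functions $Q$ and $\bar Q$ solve linear equations whose coefficients are polynomials in $\rho$. They can therefore be continued holomorphically along any path of the $x$-plane which avoids the poles of $\rho$. The same then holds for $Y$ and for $m$. In particular, the zeros of $\rho$ are not singularities of the solutions of \eqref{eq:M}.

\begin{lemma}\label{LE:pole}
Let $x_0$ be a pole of $\rho$ and $X=x-x_0$. Near $x_0$, equation \eqref{eq:M} has three holomorphic solutions $m_n=X^n+O(X^4)$, $n=0,2,3$, and a fourth solution
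$$\rho+C_0\,m_3\log X+(\text{holomorphic}),\qquad C_0\ne0 .$$
\end{lemma}

\begin{proof}
By \eqref{eq:ode}, $\lambda\rho^2\sim X^{-2}$. Thus $2\rho'/\rho\sim-2/X$ and $B\sim2/X^2$. The point $x_0$ is regular singular, and
$$\MM X^n=(n+1)n(n-2)(n-3)X^{n-4}+O(X^{n-3}).$$
By the method of Frobenius, for every holomorphic $h$ the equation $\MM m=h$ has a holomorphic solution which is $O(X^4)$.

The functions $\MM1$ and $\MM X^3$ are holomorphic. The function $\MM X^2$ has at most a simple pole. Its residue is zero, because $\MM X^2-\sigma^2X^2$ is the derivative of a meromorphic function. This gives $m_0$, $m_2$ and $m_3$.

Finally, $\MM\rho=\sigma^2\rho$ by \eqref{eq:U}, and this function has a simple pole. Since $\MM(m_3\log X)-12/X$ is holomorphic, a unique $C_0\neq0$ makes $\MM(\rho+C_0m_3\log X)$ holomorphic.
\end{proof}

We now join $\zeta_-$ to $\zeta_+$ by an arc $\gamma$ through $-1$, which does not meet $[0,\infty]$.

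If $\lambda>0$, then $1-\lambda<s<1+\lambda$, the poles are negative, and $\gamma$ is the real segment. We parametrize it by $x=i\pi/\kappa+y$, $|y|<L$. There,
\begin{equation}\label{eq:g+}
\eta=\frac{2\kappa^2}{1+\lambda-s\cosh\kappa y}\ge\frac{1+\lambda+s}{2\lambda}>1,\qquad\text{so that }\rho<0 .
\end{equation}
If $\lambda<0$, then $s>1+\lambda$, the poles lie on the unit circle, and $\gamma$ is an arc of this circle. We parametrize it by $x=i\pi/\kappa+iy$, $|y|<L$. There,
\begin{equation}\label{eq:g-}
\eta=\frac{2\kappa^2}{1+\lambda-s\cos\kappa y}\le\frac{1+\lambda+s}{2\lambda},\qquad\text{so that }\rho>\frac1{|\lambda|}\ge2 .
\end{equation}

\begin{lemma}[Positivity along the cut]\label{LE:cut}
Let $\sigma$ be real and nonzero. A solution of \eqref{eq:M} along $\gamma$ which is a multiple of $m_3$ near each endpoint is zero.
\end{lemma}

\begin{proof}
Write the solution as $\rho u$. Then $u$ vanishes to order four at $y=\pm L$, so no boundary terms appear below. We multiply \eqref{eq:U} by $\bar u$ and integrate over $(-L,L)$.

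\emph{Case $0<\lambda\le\frac13$.} Let $h=\partial_yu$. The real part of the identity reads
\begin{equation}\label{eq:en}
\int|\rho||h'|^2-A|h|^2+\sigma^2|\rho||u|^2=0 .
\end{equation}
Set $h_0=\rho^{-2}>0$. By \eqref{eq:flux}, \eqref{eq:A} and \eqref{eq:ode},
$$
G:=\frac{(\rho h_0')'-Ah_0}{h_0}=2\rho''+c^2-\varpi-\rho\varpi'
=-\kappa^2+(3+3\lambda-2\kappa^2)\eta+\tfrac32(1-3\lambda)\eta^2 .
$$
This is positive by \eqref{eq:g+}. Since $|\rho|=-\rho$, we have
$$\int|\rho||h'|^2-A|h|^2=\int|\rho|h_0^2\,|(h/h_0)'|^2+G|h|^2\ge0,$$
and \eqref{eq:en} gives $u=0$.

\emph{Case $-\frac12\le\lambda<0$.} Now $\partial_x=-i\partial_y$, and the identity reads
$$\int\rho|\partial_y^2u|^2-A|\partial_yu|^2+2ic\sigma\,\bar u\,\partial_yu+\sigma^2\rho|u|^2=0 .$$
The third term is bounded in modulus by $\sigma^2\rho|u|^2+c^2\rho^{-1}|\partial_yu|^2$. Moreover, by \eqref{eq:A} and \eqref{eq:g-},
$$A+\frac{c^2}\rho\le-\frac{\rho^2}2-\frac{3\rho}2-\frac3\rho+\frac{21}4\le-2-3\sqrt2+\frac{21}4<0 .$$
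Hence $\partial_yu=0$, and $u=0$.
\end{proof}

\subsection{End of the proof of Proposition \ref{PR:tail}}

Write $m=e^{bx}M(\zeta)$. By assumption, $M$ is asymptotic to a power series in $\zeta$ at $0$ and to a power series in $1/\zeta$ at $\infty$. These points are regular singular for the equation of $M$, so both series converge (see \cite[Chapter 4]{CL}). Their sums are equal to $M$, since no nonzero solution decays faster than all exponentials.

Thus $M$ is holomorphic in a neighborhood of the arc $[0,\infty]$ of the Riemann sphere. The complement of $\gamma\cup[0,\infty]$ is an annulus, and $M$ is single-valued along a loop around $[0,\infty]$. Consequently, $M$ extends holomorphically to the complement of $\gamma$.

The difference of the two boundary values of $m$ on $\gamma$ solves \eqref{eq:M}. By Lemma \ref{LE:pole}, it is a multiple of $m_3$ near each endpoint. By Lemma \ref{LE:cut}, it is zero. Since $C_0\neq0$, this means that $m$ has no component on the fourth solution of Lemma \ref{LE:pole} at either pole. Hence $M$ is holomorphic on the whole sphere, and so it is constant. But $\MM e^{bx}\sim4be^{bx_0}X^{-3}$ at a pole, so this constant is zero. Therefore $m=0$ and $Y=0$. \qed

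\section{Preliminary long time arguments}

\subsection{The linearized flow in weighted spaces}

The exponential rates at $\pm\infty$ of the solutions of $\LL(\sigma)Y=0$ are the roots $p$ of
$$\PP_c(\sigma,p)=p^4-p^2+(\sigma-cp)^2=p^4-\kappa^2p^2-2c\sigma p+\sigma^2 .$$
We label them so that $\re p_1\ge\re p_2\ge\re p_3\ge\re p_4$.

Suppose that $\re p_1>\re p_2$. Up to a factor, there is a unique solution $Y$ such that $e^{-p_1x}Y$ is bounded at $-\infty$. The function $e^{-p_1x}Y$ has a nonzero limit at $-\infty$, and it has a limit $D(\sigma)$ at $+\infty$. We call $D$ the \emph{transmission coefficient}. With a local choice of normalization, it is holomorphic in $\sigma$. It is also continuous with respect to the coefficients of the equation, as long as they approach their limits at a uniform exponential rate. These facts follow from the Volterra equation for $e^{-p_1x}Y$; see \cite[Chapter 3]{CL} and \cite{PW}. Set
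$$\Sigma_c=\big\{\sigma\in\mathbb C:\ |\sigma|\le20,\quad\re p_1\ge\re p_2+2\kappa,\quad D(\sigma)=0\big\}.$$
The next three lemmas are proved in Appendix A.

\begin{lemma}[Roots]\label{LE:roots}
\begin{enumerate}
\item[\rm(i)] If $\re\sigma\ne0$, then $\re p_2>0>\re p_3$.
\item[\rm(ii)] If two roots, counted with multiplicity, have the same real part $\nu>0$, then $\sigma$ is real and these roots satisfy $(\im p)^2\le3\nu^2-\kappa^2$.
\item[\rm(iii)] Let $0<\nu<\kappa$. Every point of the set $\{\PP_c=0,\ \re p=\nu,\ \re\sigma>0\}$ is joined within this set to a point where $\re\sigma<2\nu$, by a path along which $\re\sigma$ does not increase.
\end{enumerate}
\end{lemma}

\begin{lemma}[Resolvent]\label{LE:res}
\begin{enumerate}
\item[\rm(i)] If $\re\sigma\neq0$, then $\LL(\sigma)$ has no kernel in $L^2$.
\item[\rm(ii)] The zeros of $D$ are isolated. In particular, $\Sigma_c$ is finite.
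\item[\rm(iii)] Let $\nu>0$ and $k\in\mathbb N$. The inverse $R_\nu(\sigma)$ of $\LL(\sigma)$ on $e^{\nu x}H^k$ is meromorphic on the set where $\re\sigma\ne0$ and no root has real part $\nu$. For $\re\sigma$ bounded and $|\im\sigma|$ large, it exists and is bounded, locally uniformly in $\nu$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Nearly integrable case]\label{LE:small}
There exists $\lambda_0>0$ such that $\Sigma_c=\emptyset$ for all $|\lambda|\le\lambda_0$ and all $0<|c|<1$.
\end{lemma}

We deduce that solutions of the linearized equation have expansions as $t\to-\infty$. Here $z$ denotes the variable in the frame of the soliton.

\begin{lemma}[Linear expansion]\label{LE:lin}
Let $0<\mu\le\kappa/2$, $2\mu\le\omega<\omega'$ and $\Theta(z)=\min(e^{\mu z},e^{\mu z/2})$. Assume that, for $t\le0$,
$$r=\OO(e^{\omega t}\Theta),\qquad \LL(\partial_t)r=U_0+\OO(e^{\omega't}\Theta),$$
where $U_0$ is a finite sum of terms $t^le^{\sigma t}g(z)$ with $\omega\le\re\sigma<\omega'$, $g\in\YY^2$ and $g=\OO(\Theta)$. Then $r=U+\OO(e^{\omega't}\Theta)$, where $U$ is a sum of the same form.
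\end{lemma}

\begin{proof}
Let $I=(\mu/2,\mu)$ and $\hat r(\sigma)=\int e^{-\sigma t}\chi(t+1)r\,dt$. This function is holomorphic for $\re\sigma<\omega$, with values in $e^{\nu z}H^k$ for all $\nu\in I$ and all $k$. It satisfies $\LL(\sigma)\hat r=\hat H$, where $\hat H$ extends meromorphically to $\re\sigma<\omega'$ with values in the same spaces. The function $\hat H$ has finitely many poles, its principal parts have coefficients in $\YY^2$, and it decays rapidly as $|\im\sigma|\to\infty$.

We claim that, for $0<\re\sigma<\omega'$, the function $R_\nu(\sigma)\hat H(\sigma)$ does not depend on $\nu\in I$. It does not change when $\nu$ moves without crossing the real part of a root. Consider the complex curve
$$\Gamma=\{(\sigma,p):\ \PP_c(\sigma,p)=0,\ \re p\in I,\ 0<\re\sigma<\omega'\}.$$
By Lemma \ref{LE:roots}(ii) and $3\mu^2<\kappa^2$, at a point of $\Gamma$ the root $p$ is simple and is the only root with its real part. The jump of $R_\nu(\sigma)\hat H(\sigma)$ as $\nu$ crosses $\re p$ is therefore a meromorphic function on $\Gamma$, with values in $L^2_{\rm loc}$. It vanishes where $\re\sigma<\omega$, since there $R_\nu\hat H=\hat r$. By Lemma \ref{LE:roots}(iii), every component of $\Gamma$ meets this region. So the jump vanishes identically, which proves the claim.

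It follows that $\hat r$ extends meromorphically to $\re\sigma<\omega'$, with values in $e^{\nu z}H^k$ for all $\nu\in I$. (If $\nu$ is the real part of a root, use two neighboring weights.) By Lemma \ref{LE:res}(iii), the extension has finitely many poles and decays rapidly in vertical strips. We move the line of integration in the inversion formula to $\re\sigma=\omega'-\epsilon$, and we let $U$ be the sum of the residues.

At each pole $\sigma_0$, the coefficients of the principal part of $\hat r$ solve a triangular system of equations $\LL(\sigma_0)g=h$. If $h\in\YY^2$, then $g\in\YY^2$ by variation of constants, because $\pm\infty$ are regular singular points in the variable $e^{-\kappa|z|}$. Hence $U$ has the required form.
\end{proof}

\subsection{Decay in space of a pure $2$-soliton}

From now on, $\psi$ is a pure $2$-soliton. We use the coordinates
$$\xi_j=x-c_jt,\qquad\text{so that}\quad \xi_2=\xi_1+dt,\qquad d=c_1-c_2\in(0,2).$$

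\begin{lemma}[Decay and regularity]\label{LE:decay}
For some $\delta>0$, we have $\psi-\Psi^\pm=\OO(e^{-\delta(|\xi_1|+|\xi_2|)})$ on $\pm t\ge-1$.
\end{lemma}

\begin{proof}
Let $\Psi=\chi(t)\Psi^-+(1-\chi(t))\Psi^+$ and $w=\psi-\Psi$. It suffices to estimate $w$. Note that $w$ is bounded, and that $\mathcal S(\Psi)$ and all its derivatives decay exponentially in $(t,x)$.

\emph{Step 1. Weighted $L^2$ bound.} Fix $c_*\in(\max|c_j|,1)$ and set $z=x-c_*\sqrt{1+t^2}-R$. By \eqref{eq:pure} and continuity in $H^1$, the function $\eta=1-|\psi|^2$ is as small as we wish on $\{z\ge0\}$ if $R$ is large. In this region, the momentum density $\mathfrak p=-\eta v$ satisfies
$$
\partial_t\mathfrak p+\partial_x\mathfrak q=\tfrac12\partial_x^3(\rho-1-\log\rho),\qquad
\mathfrak q=(2\rho-1)v^2+\frac{2\rho+1}{4\rho^2}(\partial_x\rho)^2+(\rho-1)f-F .
$$
For $H^1$ solutions, this identity is justified by regularization in $x$. To leading order, $\mathfrak q$ is $v^2+\frac34(\partial_x\eta)^2+\frac14\eta^2$. Hence $\mathfrak q-c_*|\mathfrak p|\ge C^{-1}(|\partial_x\psi|^2+\eta^2)$.

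Let $\phi_n(z)=(1-\chi(z))\,e^{\epsilon z}/(1+e^{\epsilon z}/n)$. This function is bounded and nondecreasing, and $|\phi_n'''|\le\epsilon^2\phi_n'+C\mathbf 1_{[0,1]}$ uniformly in $n$. For $\epsilon$ small, we obtain
$$\frac d{dt}\int\phi_n(z)\,\mathfrak p\,dx\ge\frac1C\int\phi_n'(z)|\partial_x\psi|^2dx-C\int_{0\le z\le1}\eta^2dx .$$
By \eqref{eq:pure}, the last term is integrable in time, and $\int\phi_n\mathfrak p\to0$ as $t\to+\infty$ and as $t\to-\infty$. Integrating over $\RR$ and letting $n\to\infty$, we get $\iint_{z\ge1}e^{\epsilon z}|\partial_x\psi|^2<\infty$.

The same bound holds for $\partial_x\Psi$. By Hardy's inequality, it then holds for $w$ in place of $\partial_x\psi$. We argue in the same way for $x<0$, and we use \eqref{eq:pure} in the region $|x|\le2|t|+C$. This gives $\Omega w\in L^2(\RR^2)$, where $\Omega=\cosh(\delta t)\cosh(\delta x)$ and $\delta>0$ is small.

\emph{Step 2. Derivatives.} Assume that $\Omega w\in H^k(\RR^2)$ for some real $k\ge0$. The function $h=(i\partial_t+\partial_x^2)w$ is the sum of $-\mathcal S(\Psi)$ and of a polynomial in $w,\bar w$ without constant term. The product estimate in $H^k\cap L^\infty$, applied on unit squares, gives $\Omega h\in H^k$.

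Let $\ell$ be one of the four functions $\pm\delta t\pm\delta x$. At the frequency $(k_0,k_1)$, the symbol of $e^\ell(i\partial_t+\partial_x^2)e^{-\ell}$ has real part $-k_0-k_1^2+\delta^2$ and imaginary part $\pm2\delta k_1+O(1)$. At infinity, its modulus is thus at least $C^{-1}(|k_0|+|k_1|)^{1/2}$. Hence $e^\ell w\in H^{k+1/2}$, and so $\Omega w\in H^{k+1/2}$. We conclude by induction and Sobolev embedding, after decreasing $\delta$.
\end{proof}

\section{Asymptotic expansion of a pure $2$-soliton}

We regard $\psi$ as a function of $(\xi_1,\xi_2)$. It has four \emph{ends}, obtained by keeping $\xi_j$ bounded and letting $\xi_k\to\pm\infty$, where $\{j,k\}=\{1,2\}$.

\begin{proposition}[Structure of a pure $2$-soliton]\label{PR:exp}
\begin{enumerate}
\item[\rm(i)] Expansions. At each end, for the appropriate shift $x_j\in\{x_j^+,x_j^-\}$,
\begin{equation}\label{eq:exp}
\psi\sim Q_{c_k}(\pm\infty)\,Q_{c_j}(\xi_j-x_j)+\sum_{b,l}\xi_k^l\,e^{-b|\xi_k|}\,\psi_{b,l}(\xi_j),\qquad\re b>0,\quad\psi_{b,l}\in\YY .
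\end{equation}
Finitely many terms have $\re b$ below any given bound. The expansion holds to all orders, with all derivatives, locally uniformly in $\xi_j$.
\item[\rm(ii)] Matching. In each quadrant of the $(\xi_1,\xi_2)$-plane, expanding first in $\xi_1$ and then in $\xi_2$ gives the same formal double series as expanding in the opposite order.
\end{enumerate}
\end{proposition}

Two of the quadrants lie between the solitons, and each of them involves only one time direction. They are treated in Section 4.1. The two exterior quadrants connect the past with the future, and they are treated in Section 4.2.

\subsection{Approximate solutions in one time direction}

We work on $t\le0$, where $\xi_2\le\xi_1$, and we set $w=\psi-\Psi^-$. Fix $\mu=\frac14\min(\kappa_1,\kappa_2,\delta,\delta d)$. For $|\alpha-\beta|\le\mu$, let
$$W_{\alpha,\beta}=\min\big(e^{\beta dt+\mu\xi_1},\ e^{-\alpha\xi_1+\beta\xi_2},\ e^{\alpha dt-\mu\xi_2}\big).$$
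The minimum is given by the first expression for $\xi_1\le0$, by the second one for $\xi_2\le0\le\xi_1$, and by the third one for $\xi_2\ge0$.

A product $g(\xi_1)h(\xi_2)$ with $g,h\in\YY$ is called \emph{admissible} if
$$\ord_+g+\ord_+h\ge\mu\qquad\text{and}\qquad\ord_-g+\ord_-h\ge\mu .$$
Let $\TT$ be the space of finite sums of admissible products. It is stable under products, conjugation, differentiation, and multiplication by either soliton. With obvious notation,
$$\mathcal S(\Psi^-)=2Q_1'Q_2'-\big(f(\rho_1\rho_2)-f(\rho_1)-f(\rho_2)\big)Q_1Q_2 .$$
The polynomial in parentheses is divisible by $\eta_1\eta_2$. Hence $\mathcal S(\Psi^-+T)\in\TT$ for all $T\in\TT$.

\begin{lemma}\label{LE:app}
There are arbitrarily large $\alpha,\beta$ with $|\alpha-\beta|=\mu/2$ for which there is $T\in\TT$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $r:=w-T=\OO(W_{\alpha,\beta})$.
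\item[\rm(ii)] For $\xi_1,\xi_2\le-1$, $T$ is a finite sum of terms $\xi_2^le^{b\xi_2}g(\xi_1)$ with $\re b<\beta$.
\item[\rm(iii)] The error $\mathcal R=\mathcal S(\Psi^-+T)$ is $\OO(W_{\alpha,\beta})$. It is a finite sum of admissible products with $\ord_+g\ge\alpha$ and $\ord_-h\ge\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. {\rm(i)} implies {\rm(iii)}.} The bound follows from $\mathcal S(\psi)=0$. Write $\mathcal R=\sum g_i(\xi_1)h_i(\xi_2)$, with admissible terms. Let $g_i^<$ be the sum of the terms with $\re a<\alpha$ in the expansion of $g_i$ at $+\infty$. For fixed $\xi_2$, we have $\mathcal R=\OO(e^{-\alpha\xi_1})$, and so $\sum g_i^<h_i=0$. We may therefore replace $g_i$ by $g_i-(1-\chi)g_i^<$, which lowers neither of its orders. We then treat the $h_i$ at $-\infty$ in the same way.

\emph{Step 2. Induction.} By Lemma \ref{LE:decay}, we may start with $T=0$ and $(\alpha,\beta)=(\delta,\delta-\mu/2)$. Assume that the conclusion holds with $\beta=\alpha-\mu/2$, and let $\beta'=\alpha+\mu/2$. We construct an approximation for the pair $(\alpha,\beta')$. With $\Theta=\Theta(\xi_1)$ as in Lemma \ref{LE:lin}, we have
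$$
W_{\alpha,\beta}\le e^{\beta dt}\Theta,\qquad \min(1,e^{\mu\xi_2})\,W_{\alpha,\beta}\le W_{\alpha,\beta'}\le e^{\beta'dt}\Theta .
$$
The last inequality is an equality for $\xi_2\le0$, and $W_{\alpha,\beta'}=W_{\alpha,\beta}$ for $\xi_2\ge0$.

Let $e^{i\vartheta}=Q_{c_2}(-\infty)$. Both $\psi$ and $\psi-r$ differ from $e^{i\vartheta}Q_{c_1}(\xi_1-x_1^-)$ by $\OO(\min(1,e^{\mu\xi_2}))$. Thus, for the operator $\LL$ of the first soliton,
$$\LL(\partial_t)(e^{-i\vartheta}r,e^{i\vartheta}\bar r)=-(e^{-i\vartheta}\mathcal R,e^{i\vartheta}\bar{\mathcal R})+\OO(e^{\beta'dt}\Theta).$$

Consider a product $gh$ from (iii). Let $h^<$ be the sum of the terms $\xi_2^le^{b\xi_2}$ with $\re b<\beta'$ in the expansion of $h$ at $-\infty$. For these terms, $\re b\ge\beta$ and
$$e^{b\xi_2}g(\xi_1)=e^{bdt}\,e^{b\xi_1}g(\xi_1),\qquad e^{b\xi_1}g(\xi_1)=\OO(\Theta).$$
The bound follows from admissibility at $-\infty$, and from $\re b-\alpha<\mu/2$ at $+\infty$. Moreover, $g\,(h-h^<)=\OO(e^{\beta'dt}\Theta)$. Indeed, this function is $\OO(W_{\alpha,\beta'})$ for $\xi_2\le0$. For $\xi_2\ge0$, both $gh$ and $gh^<$ are $\OO(e^{-\alpha\xi_1+\beta'\xi_2})$.

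We can thus apply Lemma \ref{LE:lin} with $\omega=\beta d\geq2\mu$ and $\omega'=\beta'd$. It gives $r=U+\OO(e^{\beta'dt}\Theta)$. Since $t=(\xi_2-\xi_1)/d$, the function $U$ is a finite sum of terms $\xi_2^le^{b\xi_2}g(\xi_1)$ with $\re b<\beta'$ and $\re b+\ord_-g\ge\mu$. Hence $T+\chi(\xi_2)U$ belongs to $\TT$ and satisfies (i) and (ii) for $(\alpha,\beta')$.

The reflection $x\to-x$ exchanges the roles of the two solitons. The same argument therefore takes us from $(\alpha,\beta')$ to $(\alpha+\mu,\beta')$. The term added in this step contains the factor $\chi(-\xi_1)$, so it does not affect (ii). Repeating the two steps proves the lemma.
\end{proof}

A finite sum of products of functions of $\YY$ has an expansion at each end, and its two iterated expansions coincide. Letting $\alpha,\beta\to\infty$, we obtain \eqref{eq:exp} at the two ends contained in $t\le0$, and the matching in the quadrant $\xi_2<0<\xi_1$. The symmetry
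\begin{equation}\label{eq:sym}
\psi(t,x)\mapsto\bar\psi(-t,-x)
\end{equation}
preserves pure $2$-solitons and their speeds, and it changes $\xi_j$ into $-\xi_j$. It gives the corresponding statements for $t\ge0$.

\subsection{Matching of the incoming and outgoing tails}

By \eqref{eq:sym}, it remains to treat the quadrant $\xi_1,\xi_2<0$. We multiply $\psi$ and its approximations by a constant phase so that $\psi\to1$ as $x\to-\infty$, and we identify complex numbers with real vectors. Then $u=\psi-1$ solves
$$\partial_tu=\mathsf M(\partial_x)u+\mathcal N(u),\qquad\mathsf M(p)=\begin{pmatrix}0&-p^2\\p^2-1&0\end{pmatrix},$$
where $\mathcal N$ is a polynomial without constant or linear term.

Let $\Phi^-$ and $\Phi^+$ be the formal double series of $u$ obtained from the ends $\xi_2\to-\infty$ and $\xi_1\to-\infty$ respectively. Their terms are polynomials times $e^{a\xi_1+b\xi_2}$. We call $p=a+b$ the \emph{spatial exponent} of such a term. All terms satisfy $\re p\ge\mu$. Those of $\Phi^-$ have $\re b\ge0$, and those of $\Phi^+$ have $\re a\ge0$. Therefore,
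\begin{equation}\label{eq:common}
\text{a term common to $\Phi^-$ and $\Phi^+$ satisfies}\quad 0\le\re a\le\re p,\quad 0\le\re b\le\re p .
\end{equation}

Let $V_N^\pm$ be the approximations of $u$ given by Lemma \ref{LE:app} and \eqref{eq:sym}, with $\alpha,\beta\ge N$. Set $r_N^\pm=u-V_N^\pm$. By Lemma \ref{LE:app}(ii), in the range $\re p<N$, the expansion of $V_N^-$ as $x\to-\infty$ consists exactly of the terms of $\Phi^-$ with $\re b<\beta$. The symmetric statement holds for $V_N^+$.

We prove the following property for $\nu=\mu,2\mu,3\mu,\dots$
\begin{equation}\label{eq:H}
\text{For all $K$ and all $N\ge N(K,\nu)$,}\qquad r_N^\pm=\OO\big(e^{-K|t|}\min(1,e^{\nu x})\big)\quad\text{on }\pm t\ge-1 .
\end{equation}
It implies that $V_N^+-V_N^-=\OO(e^{\nu x})$ for $|t|\le1$, so that $\Phi^+$ and $\Phi^-$ agree in the range $\re p<\nu$. This will complete the proof of Proposition \ref{PR:exp}.

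For $\nu=\mu$, \eqref{eq:H} follows from Lemmas \ref{LE:decay} and \ref{LE:app}. Assume it for some $\nu$, and let $\nu'=\nu+\mu$. Below, $K\ge2$ is arbitrary and $N$ is large depending on $K$ and $\nu$.

\medskip
\emph{Step 1. Equation of the remainder.} We claim that the expansion of the error $\mathcal R$ of $V_N^-$ has no term with $\re p<\nu'$. By Lemma \ref{LE:app}(iii), such a term would have $\re b\ge\beta$. But in this range, the linear part of the equation produces only terms with $\re b<\beta$. The nonlinear part produces only products of terms with $\re p<\nu$. By \eqref{eq:common}, these products have $\re b<\nu'\le\beta$. This proves the claim.

Now expand both factors of each product in Lemma \ref{LE:app}(iii) to a high order. For $\xi_1\le0$, this writes $\mathcal R$ as a sum of functions $\OO(e^{a\xi_1+b\xi_2})$ with $b\ge\beta$ and $a+b\ge\nu'$. Hence $\mathcal R=\OO(e^{\beta dt+\nu'\xi_1})$ there. For $\xi_1\ge0$, we use $\mathcal R=\OO(W_{\alpha,\beta})$. The same argument applies to $V_N^+$. Since $u$ and $V_N^\pm$ are $\OO(\min(1,e^{\mu x+|t|}))$, we obtain
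\begin{equation}\label{eq:rpm}
(\partial_t-\mathsf M(\partial_x))r_N^\pm=\OO\big(e^{-K|t|}\min(1,e^{\nu'x})\big).
\end{equation}

For $|t|\le1$ and $x\le0$, we have $r_N^--r_N^+=V_N^+-V_N^-=Z+\OO(e^{\nu'x})$, where $Z$ is a finite sum of terms with $\nu\le\re p<\nu'$. By \eqref{eq:rpm}, $\partial_tZ=\mathsf M(\partial_x)Z$. Set $r=\chi(t)r_N^-+(1-\chi(t))r_N^+$. On $\RR^2$,
\begin{equation}\label{eq:r}
H:=(\partial_t-\mathsf M(\partial_x))r=\chi'(t)(r_N^--r_N^+)+\OO\big(e^{-K|t|}\min(1,e^{\nu'x})\big).
\end{equation}

\medskip
\emph{Step 2. The tails agree.} Let $\hat H(\tau,p)=\iint e^{-\tau t-px}H\,dx\,dt$, and define $\hat r$ in the same way. For $|\re\tau|<K$ and $0<\re p<\nu$, we have $(\tau-\mathsf M(p))\hat r=\hat H$. By \eqref{eq:r}, $\hat H$ extends meromorphically to the tube
$$\mathcal B=\{|\re\tau|<K,\ 0<\re p<\nu'\}.$$
Up to a holomorphic function, it is equal there to
$$\int\chi'(t)e^{-\tau t}\tilde Z(t,p)\,dt,\qquad \tilde Z(t,p)=\int_{-\infty}^0e^{-px}Z(t,x)\,dx,$$
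where $\tilde Z$ is continued as a rational function of $p$.

The characteristic curve $\tau^2=p^2-p^4$, $\re p>0$, is parametrized by $p=\sin\theta$, $\tau=-\sin\theta\cos\theta$, with $0<\re\theta<\pi$. Each component of its intersection with $\mathcal B$ meets $\{\re p<\nu\}$. Indeed, $\re p$ and $|\re\tau|$ do not increase when $\im\theta$ moves to $0$, and one can then move $\theta$ toward $0$ or $\pi$.

On this curve, the row vector $\ell(\theta)=(\cos\theta,\sin\theta)$ satisfies $\ell\,\mathsf M(p)=\tau\ell$. Thus $\ell\hat H=0$ for $\re p<\nu$. By analytic continuation, this holds on the whole curve in $\mathcal B$. Next, $(\partial_t-\mathsf M(p))\tilde Z$ consists of boundary terms at $x=0$, so it is a polynomial in $p$. Hence $e^{-\tau t}\ell\tilde Z(t,p)-\ell\tilde Z(0,p)$ is entire in $\theta$. Since $\int\chi'=-1$, it follows that $\ell(\theta)\tilde Z(0,\sin\theta)$ has no pole on the curve in $\mathcal B$.

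Apply this at $\theta$ and at $\pi-\theta$. We find that $\tilde Z_2(0,\sin\theta)$ and $\cos\theta\,\tilde Z_1(0,\sin\theta)$ are regular. The factor $\cos\theta$ can be removed, because at $\theta=\pi/2$ a pole in $p$ has order at least two in $\theta$. So $Z(0,\cdot)$ has no term with spatial exponent $p$ if $|\re\sqrt{p^2-p^4}|<K$. The same holds for $Z(t,\cdot)$, since the terms with a given $p$ solve a linear ordinary differential system in $t$.

Any given $p$ is reached by taking $K$, and then $N$, large. Hence $\Phi^+$ and $\Phi^-$ agree in the range $\re p<\nu'$. By \eqref{eq:common}, all terms in this range appear in both $V_N^+$ and $V_N^-$. Therefore $Z=0$.

\medskip
\emph{Step 3. Division.} Now $\hat H$ is holomorphic in $\mathcal B$, and it decays rapidly in the imaginary directions. For $\re p<\nu$, we have
$$(\tau^2-p^2+p^4)\,\hat r=(\tau+\mathsf M(p))\hat H .$$
As in Step 2, the right-hand side vanishes on the whole characteristic curve in $\mathcal B$. The gradient of $\tau^2-p^2+p^4$ does not vanish on this curve. So $\hat r$ extends holomorphically to $\mathcal B$.

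For fixed $p$, every point $\tau$ is the center of a circle of radius at most $1$ which stays at distance at least $1/7$ from $\pm\sqrt{p^2-p^4}$. By the maximum principle, $\hat r$ decays rapidly for $|\re\tau|<K-1$. Moving the contours in the inversion formula gives $r=\OO(e^{-(K-1)|t|}\min(1,e^{\nu'x}))$. Since $Z=0$, the same bound holds for $r_N^\pm$. This proves \eqref{eq:H} for $\nu'$. \qed

\section{Nonexistence of a pure $2$-soliton}

\subsection{The tail of lowest order}

\begin{proposition}\label{PR:star}
Let $\lambda\neq0$, and assume that there is a pure $2$-soliton. Then its two speeds can be labelled $c,c'$ so that the following holds, with $\kappa=\sqrt{1-c^2}$. There exist $\sigma\in\Sigma_c$ and an integer $1\le n\le5/\kappa$ such that the roots of $\PP_c(\sigma,\cdot)$ satisfy
\begin{gather}
\sigma=(c-c')b,\qquad b=p_2+n\kappa,\qquad\re p_2>0,\qquad\re p_1\ge\re b+\kappa,\label{eq:star}\\
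|\im p_2|\le\sqrt3\,\re p_2,\qquad|p_1^2-\kappa^2|\le4d(1+d).\label{eq:star2}
\end{gather}
\end{proposition}

\begin{proof}
Consider the expansions \eqref{eq:exp} of the pair $(\psi,\bar\psi)$. We say that a term $\xi_k^le^{-b|\xi_k|}$ is \emph{regular} if $l=0$ and $b\in\kappa_k\mathbb N$. Products of regular terms are regular.

\emph{Step 1. Some term is not regular.} Suppose that all terms at the four ends are regular. At the end $\xi_2\to-\infty$, the first correction is then $e^{\kappa_2\xi_2}\psi_{\kappa_2,0}(\xi_1)$, and it solves the linearized equation. After removing the constant phase and the shift, it gives a solution $Y$ of $\LL(\kappa_2d)Y=0$ for the first soliton.

By Proposition \ref{PR:exp}(ii), the expansions of $e^{-\kappa_2z}Y(z)$ contain only nonnegative integer powers of $e^{-\kappa_1|z|}$. Their constant terms are nonzero, since they come from the term of degree one of $Q_{c_2}$. This contradicts Proposition \ref{PR:tail}.

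\emph{Step 2. The first irregular term.} Among all irregular terms at the four ends, choose one with $\re b$ minimal. For this $b$ and this end, take $l$ maximal. By \eqref{eq:sym}, we may assume that the end is $\xi_k\to-\infty$. Set $c=c_j$ and $c'=c_k$, so that $\xi_k=\xi_j+(c-c')t$.

We identify the coefficient of $\xi_k^le^{b\xi_k}$ in \eqref{CQ}. Products of two or more corrections do not contribute, since their factors would be of lower order, hence regular. We obtain a nonzero solution $Y=e^{bz}G(z)$ of $\LL(\sigma)Y=0$, with $\sigma=(c-c')b$.

By Proposition \ref{PR:exp}(ii), every term $z^{l'}e^{-a|z|}$ in the expansions of $G$ occurs at one of the two ends of the other soliton. The value $a=0$ is impossible, because the corresponding coefficient is a multiple of a translate of $Q_{c'}$, which has only regular terms. So $\re a>0$.

The leading exponents of $Y$ are roots of $\PP_c(\sigma,\cdot)$. They have the form $b+a'$ at $-\infty$ and $b-a$ at $+\infty$. In particular, $Y$ decays at $-\infty$. Since $\re\sigma\ne0$, Lemmas \ref{LE:res}(i) and \ref{LE:roots}(i) give $\re(b-a)>0$. Therefore
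$$p_1=b+a',\qquad p_2=b-a,\qquad D(\sigma)=0 .$$
As $\re a<\re b$, minimality gives $a=n\kappa$ with $n\ge1$, and thus $\re b>\kappa$. The exponent $a'$ either belongs to $\kappa\mathbb N$ or satisfies $\re a'\ge\re b$. In both cases, $\re a'\ge\kappa$. This proves \eqref{eq:star}.

\emph{Step 3. Bounds.} The number $\sigma'=(c-c')n\kappa$ is real, and $\sigma-cp_2=\sigma'-c'p_2$. So $p_2$ and $\bar p_2$ are roots of $\PP_{c'}(\sigma',\cdot)$, and Lemma \ref{LE:roots}(ii) gives the first bound in \eqref{eq:star2}. It follows that $|b|\le2\re b\le2|p_1|$, so that $|\sigma|\le2d|p_1|$. The equation $p_1^2(p_1^2-\kappa^2)=2c\sigma p_1-\sigma^2$ now gives the second bound.

Since $d<2$, we get $|p_1|\le5$, $n\kappa\le5$ and $|\sigma|\le20$. Finally, $\re p_1\ge\re p_2+2\kappa$ by \eqref{eq:star}. Hence $\sigma\in\Sigma_c$.
\end{proof}

\subsection{Proof of Theorems \ref{TH:1} and \ref{TH:2}}

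Theorem \ref{TH:1} follows from Proposition \ref{PR:star} and Lemma \ref{LE:small}. For Theorem \ref{TH:2}, assume that there is a pure $2$-soliton, and keep the notation of Proposition \ref{PR:star}.

\medskip
\noindent\emph{Proof of {\rm(i)}.} Let $X=\re p_1$. We have $X\ge2\kappa\ge\sqrt7/2$ and $|\im b|\le\sqrt3(X-\sqrt7/2)$. Moreover,
$$cp_1-\sigma=\big[c(X-\re b)+c'\re b\big]+ic\im p_1-i(c-c')\im b,$$
and the bracket is bounded in modulus by $\frac34X$. Since $(cp_1-\sigma)^2=p_1^2(1-p_1^2)$, we obtain
$$|p_1|\sqrt{X^2-1}\le\tfrac34|p_1|+\tfrac32\sqrt3\,(X-\sqrt7/2).$$
Dividing by $\frac34|p_1|$ and using $|p_1|\ge X$, we get
$$\frac43\sqrt{X^2-1}+\frac{\sqrt{21}}X\le1+2\sqrt3 .$$
For $X^2\ge7/4$, one has $\sqrt{X^2-1}\ge X-0.61/X$. The left-hand side is thus at least $\frac43X+\frac{15}{4X}\ge2\sqrt5$. Since $2\sqrt5>1+2\sqrt3$, this is a contradiction.

\medskip
\noindent\emph{Proof of {\rm(ii)}.} By \eqref{eq:star2}, $|p_1|\ge2\kappa$ and $d\le\kappa^2/2$, we have $3\kappa^2\le4d(1+d)\le2\kappa^2+\kappa^4$. This is impossible since $0<\kappa<1$.

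\medskip
\noindent\emph{Proof of {\rm(iii)}.} Let $\mathcal C(c)$ be the set of real numbers of the form
$$c-\frac{\sigma}{p+n\kappa},\qquad \sigma\in\Sigma_c,\quad\PP_c(\sigma,p)=0,\quad\re p\ge0,\quad1\le n\le5/\kappa .$$
It is finite by Lemma \ref{LE:res}(ii), and $c'\in\mathcal C(c)$ by \eqref{eq:star}. By the continuity of $D$, the set $\{(c,c'):c'\in\mathcal C(c)\}$ is a countable union of compact sets. It has measure zero by Fubini's theorem. \qed

\appendix

\section{Spectral properties of the linearized operator}

\subsection{Proof of Lemma \ref{LE:roots}}

If $p=ik$ is a root, with $k$ real, then $(\sigma-ick)^2=-k^2-k^4$, and so $\re\sigma=0$. For large real $|\sigma|$, the roots are close to those of $p^4+\sigma^2$ after rescaling. This gives (i).

The points of $\{\PP_c=0\}$ with $\re p>0$ are given by $p=\sin\theta$ and $\sigma=p(c-q)$, where $q=\cos\theta$ and $0<\re\theta<\pi$. We have
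\begin{equation}\label{eq:dP}
\partial_p\PP_c=2p\,(1+cq-2q^2).
\end{equation}
Let $\nu=\re p$ and $h=\cosh(\im\theta)\ge\max(1,\nu)$. Then
\begin{equation}\label{eq:env}
\re\sigma=\nu(c-\Lambda),\qquad\Lambda=\pm\Big(2h-\frac1h\Big)\sqrt{1-\frac{\nu^2}{h^2}},
\end{equation}
where the sign is that of $\cos(\re\theta)$. Since $|\Lambda|$ is strictly increasing in $h$, the numbers $\nu$ and $\re\sigma$ determine $\theta$ up to conjugation.

Two distinct roots with real part $\nu$ thus correspond to $\theta$ and $\bar\theta$, and then $\sigma$ is real. At a double root, \eqref{eq:dP} gives $q\in(-1,1)$, so $p$ and $\sigma$ are real. In both cases,
$$\PP_c(\sigma,\zeta)=(\zeta^2-2\nu\zeta+|p|^2)(\zeta^2+2\nu\zeta+\sigma^2/|p|^2).$$
The coefficient of $\zeta^2$ gives $|p|^2\le4\nu^2-\kappa^2$, which is (ii).

If $\nu<\kappa$, then $|\Lambda|\ge\sqrt{1-\nu^2}>|c|$. So $\re\sigma>0$ exactly when $\Lambda<0$. Letting $h$ decrease to $1$ in \eqref{eq:env} proves (iii). \qed

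\subsection{Proof of Lemma \ref{LE:res}}

\emph{Proof of {\rm(i)}.} We first check the stability condition $\frac d{dc}P(Q_c)<0$. Let $g=(1+\lambda)\eta-\lambda\eta^2$, which is increasing for $\eta\in[0,1]$. By \eqref{eq:ode},
$$E(Q_c)=\int_0^{\kappa^2}\frac{h\,dg}{\sqrt{\kappa^2-g}},\qquad h=\frac{\eta(1-\lambda\eta)}{1+\lambda-2\lambda\eta}.$$
The derivative of $h$ has the sign of $(1+\lambda)(1-2\lambda\eta)+2\lambda^2\eta^2>0$. Hence $dE/d(\kappa^2)>0$, and the condition follows from $dE/dc=c\,dP/dc$.

In the variables $(\eta,v)$, the linearized equation is Hamiltonian, with Hessian $\mathcal H=E''-cP''$. This operator has exactly one negative direction, and its kernel is spanned by the $x$-derivative of the soliton \cite{Lin,Ch}. Since $dP/dc<0$, it is positive on the orthogonal complement of $P'$, modulo its kernel \cite{GSS}.

A solution $Y\in L^2$ decays exponentially and gives an eigenfunction $Z$ in these variables. The quantities $\langle P',Z\rangle$ and $\langle\mathcal HZ,Z\rangle$ are conserved by the linearized flow. Since $\re\sigma\ne0$, both vanish. So $\mathcal HZ=0$, which gives $\sigma Z=0$. Then $Y=0$, as in Section 2.1.

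\medskip
\emph{High frequencies.} Let $\nu>0$, and let $\re\sigma$ be bounded. For real $k$, the symbols $(\nu+ik)^2\mp ic(\nu+ik)\pm i\sigma$ have imaginary part $2\nu k+O(1)$ and real part $\mp\im\sigma+O(1+k^2)$. For large $|\im\sigma|$, their modulus is at least $C^{-1}|\im\sigma|^{1/2}$, uniformly in $k$. The other terms of $\LL(\sigma)$ are bounded operators on each space $e^{\nu x}H^n$. A Neumann series gives the last assertion of (iii).

\medskip
\emph{Proof of {\rm(ii)}.} By Lemma \ref{LE:roots}, the open set $\{\re p_1>\re p_2\}$ contains the four open quadrants of the $\sigma$-plane. Each of its components therefore contains one of them.

Let $\re\sigma=\pm1$ and $\im\sigma\to\pm\infty$. The roots are $\pm\sqrt{\pm i\sigma}+O(1)$, so $\re p_1\to\infty$ while $\re p_2$ stays below a fixed $\nu$. If $D(\sigma)=0$, then $\LL(\sigma)$ has a kernel in $e^{\nu x}L^2$. We have just excluded this for large $|\im\sigma|$. So $D$ vanishes identically on no component, and its zeros are isolated. The set $\Sigma_c$ is compact, hence finite.

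\medskip
\emph{Proof of {\rm(iii)}.} If no root has real part $\nu$, then $\LL(\sigma):e^{\nu x}H^{k+2}\to e^{\nu x}H^k$ is Fredholm \cite{Pa}. Its index is zero, because the roots are the same at both ends. Let $Y\ne0$ be in its kernel, with $\re\sigma\neq0$. Then $Y$ decays at $-\infty$, and by (i) it does not decay at $+\infty$. This forces $\re p_2<\nu<\re p_1$ and $D(\sigma)=0$. By (ii), this happens for at most countably many $\sigma$, and the analytic Fredholm theorem applies. \qed

\subsection{Proof of Lemma \ref{LE:small}}

We argue by contradiction. Consider a sequence of triples $(\lambda,c,\sigma)$ with $\lambda\to0$ and $\sigma\in\Sigma_c$. We omit the index and pass to subsequences freely. By Lemma \ref{LE:roots}(i) and continuity, $\re p_2\ge0\ge\re p_3$. Thus $p:=p_1$ is bounded and satisfies $\re p\ge2\kappa$. In particular, $\sigma\ne0$.

\medskip
\emph{Case 1: $\kappa$ has a positive limit.} Up to a sign, $Q_c$ converges to $c-i\kappa\tanh(\kappa x/2)$, with uniform exponential tails. This follows from \eqref{eq:sol} and \eqref{eq:ode}, also when $c\to0$, since $\rho(0)(1-\lambda\eta(0))=c^2$. By continuity, $D(\sigma)=0$ for $\lambda=0$ and the limiting parameters.

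For $\lambda=0$, the squared Jost solutions of \cite{ZS} give
$$Y_\pm=\pm e^{px}\Big(p\mp\frac{i\sigma}p-\kappa\tanh\frac{\kappa x}2\Big)^2 .$$
One checks by substitution that $\LL(\sigma)Y=0$ when $\PP_c(\sigma,p)=0$. The limit of $e^{-px}Y$ at $+\infty$ vanishes only if $\sigma=0$ and $p=\kappa$. This contradicts $\re p\ge2\kappa$.

\medskip
\emph{Case 2: $\kappa\to0$.} Equation \eqref{eq:M} is invariant under $(c,\sigma)\to(-c,-\sigma)$, so we may assume that $c\to1$. Set $X=\kappa x$ and $S=\cosh^{-2}(X/2)$. Then $\eta=\kappa^2S(1+o(1))$, and \eqref{eq:M} reads
\begin{equation}\label{eq:sonic}
\PP_c(\sigma,\partial_x)m=(a_2m''+a_1m'+\sigma a_0m)',
\end{equation}
where, uniformly in $X$,
$$
a_2=\frac{2\rho'}\rho=O(\kappa^3S),\qquad a_1=B-\kappa^2=\kappa^2S(-3+o(1)),\qquad a_0=\frac{2c\eta}\rho=\kappa^2S(2+o(1)).
$$
Since $D(\sigma)=0$, there is a solution $m=e^{px}U(X)$ with $U(-\infty)=1$ and $U(+\infty)=0$.

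Let $g_0=p/\kappa$, and $g_i=(p-p_i)/\kappa$ for $i=2,3,4$. The relations $\sum p_i=0$ and $\sum p_i^2=2\kappa^2>0$ imply $|p_i|\le C\re p$ for all $i$. Therefore
\begin{equation}\label{eq:gi}
\re g_2\ge2,\qquad \re g_4\ge\re g_3\ge\re g_0\ge2,\qquad|g_i|\le C\re g_0\quad(i=0,2,3,4).
\end{equation}

\emph{Case 2a: $g_0$ has a finite limit $g$.} All the roots are $O(\kappa)$, so $\sigma=O(\kappa^3)$, and $2c\sigma/\kappa^3\to g^3-g$. In the variable $X$, equation \eqref{eq:sonic} converges to the linearized KdV equation
$$\big(m'''-m'+3Sm'-(g^3-g)m\big)'=0 .$$
By \eqref{eq:gi}, its root $g$ is strictly dominant. The corresponding solution is $e^{gX}(g-\tanh(X/2))^2$. By continuity, $U(+\infty)\to(g-1)^2/(g+1)^2\ne0$, a contradiction.

\emph{Case 2b: $|g_0|\to\infty$.} Write $\sigma=p(c-q)$, so that $q^2=1-p^2$ is bounded. With $\partial=\partial_X$, equation \eqref{eq:sonic} becomes
$$
U'=\mathcal Kh,\qquad\mathcal K=\frac1{g_2+\partial}\cdot\frac{g_0+\partial}{g_3+\partial}\cdot\frac1{g_4+\partial},
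$$
$$
h=S\,\big[-g_0(1+2q+o(1))\,U+O(1)\,U'+o(1)\,U''\big].
$$
Here $(g_i+\partial)^{-1}$ is the convolution with $e^{-g_iX}\mathbf 1_{X>0}$. By \eqref{eq:gi}, the operators
$$\frac{g_0+\partial}{g_3+\partial},\qquad\frac{g_0}{g_4+\partial},\qquad\frac{\partial}{g_4+\partial}$$
are convolutions with measures on $[0,\infty)$ whose total variations, weighted by $e^X$, are uniformly bounded. Hence the kernels of $g_0\mathcal K$ and $\partial\mathcal K$ are bounded by $Ce^{-X}\mathbf 1_{X>0}$.

It follows that $\mathcal V=|U|+|U'|+|U''|/|g_0|$ satisfies $\mathcal V(X)\le1+C\int_{-\infty}^XS\mathcal V$. By Gronwall's lemma, $\mathcal V\le C$. Integrating $U'=\mathcal Kh$ over $\RR$, we get
\begin{equation}\label{eq:last}
1=\Big|\frac{g_0}{g_2g_3g_4}\int h\Big|\le\frac C{|g_2|}\big(|1+2q|+o(1)\big).
\end{equation}
In particular, $g_2$ is bounded. Then $\partial_p\PP_c=\kappa^3g_2g_3g_4=o(|p|^3)$. Since $1-c=O(\kappa^2)=o(|p|^2)$, identity \eqref{eq:dP} gives
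$$(1-q)(1+2q)=o(|p|^2)=o(|1-q|).$$
So $1+2q\to0$, which contradicts \eqref{eq:last} because $|g_2|\ge2$. \qed

\end{document}
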